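# Monotone biased permutations mix in O(n³ log n) steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The biased adjacent transposition chain picks two neighbouring cards $a,b$ and puts $a$ first with probability $p_{ab}$. Fill conjectured in 2003 that monotone biases cannot make its spectral gap smaller than in the unbiased case. Greaves and Zhu proved this in 2026, but their bound on the gap gives only $O(n^5)$ for the mixing time, even for bounded biases. We prove that the mixing time is $O(n^3\log n)$ for every monotone bias, with an absolute constant. This order is optimal. The result needs only one of Fill's two monotonicity conditions, allows precedence constraints, and also holds for systematic scans. The proof shows that the relative entropy of the first $k$ cards, as a function of $k$ and time, is a subsolution of the discrete heat equation.

## 1. Introduction

Let $n\ge2$, and let $p_{ab}=1-p_{ba}\in[0,1]$ for distinct $a,b\in[n]$. A state is an ordering $\sigma=\sigma_1\cdots\sigma_n$ of the cards $1,\dots,n$. The update $K_j$ takes the cards $a,b$ in positions $j,j+1$ and puts $a$ ahead of $b$ with probability $p_{ab}$. The chain is
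$$P=\frac1{n-1}\sum_{j=1}^{n-1}K_j .$$
Its mixing time $t_{\rm mix}(\varepsilon)$ is the first time at which it is within total variation distance $\varepsilon$ of stationarity from every starting state. We write $t_{\rm mix}=t_{\rm mix}(1/4)$.

Following [3, 15], call $p$ **weakly monotone** if $p_{ab}\ge\frac12$ for all $a<b$ and at least one of the following holds:

- (R) $p_{ab}\le p_{ac}$ for all $a<b<c$;
- (L) $p_{bc}\le p_{ac}$ for all $a<b<c$.

Fill's **monotone** (or regular) arrays [7] satisfy both. An example is the gladiator chain, $p_{ab}=w_a/(w_a+w_b)$ with $w_1\ge\dots\ge w_n>0$. The condition $p_{ab}\ge\frac12$ alone permits exponential mixing time [3].

### Previous results

*Constant bias.* For $p\equiv\frac12$, Wilson [21] proved $t_{\rm mix}=\Theta(n^3\log n)$, and Lacoin [12] proved cutoff at $\pi^{-2}n^3\log n$. Building on Bubley and Dyer [4], Wilson also proved an $O(n^3\log n)$ bound for uniform linear extensions of a poset. For a fixed common bias, Benjamini, Berger, Hoffman and Mossel [2] proved $t_{\rm mix}=\Theta(n^2)$.

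*Structured biases.* Bhakta, Miracle, Randall and Streib [3] proved polynomial bounds for two special families. Haddadan and Winkler [10] treated three classes of interchangeable cards. For $k$ classes, with the biases between classes bounded away from $\frac12$, Miracle and Streib [14] proved $O(n^{2k+6}\log k)$. Miracle, Streib and Streib [15] improved this to $O(n^9)$ when every class has at least $C\log n$ cards.

*Strong biases.* Gheissari, Lee and Vigoda [8] proved $t_{\rm mix}=\Theta(n^2)$, without monotonicity, when $p_{ab}\ge\frac12+\eta$ for all $a<b$ and a fixed $\eta>0$.

*General monotone biases.* Greaves and Zhu [9] proved Fill's conjecture that the spectral gap is at least $(1-\cos\frac\pi n)/(n-1)$. The cases of equality are determined in [9, 11]. This gives the best previous general bound that we know of,
$$t_{\rm mix}=O\big(n^3\log(1/\mu_{\min})\big),$$
where $\mu_{\min}$ is the least stationary probability. This bound is never better than order $n^4\log n$. It is $O(n^5)$ when the $p_{ab}$ are bounded away from 1, and the truncation in Section 5 turns it into $O(n^5\log n)$ in general.

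### New results

We work in a slightly larger setting. Fix a partial order $\prec$ on $[n]$ such that $a\prec b$ implies $a<b$. The state space is the set $\mathcal L$ of its linear extensions, and $K_j$ does nothing when the two cards are comparable. The empty order gives the original chain. For $a<b$ put
$$q_{ab}=\begin{cases}0,&a\prec b,\\ p_{ba}/p_{ab},&\text{otherwise.}\end{cases}$$
Every $K_j$ is reversible with respect to
$$\mu(\sigma)=\frac1Z\prod_{\substack{a<b\\ b\text{ precedes }a\text{ in }\sigma}}q_{ab}. \tag{1}$$

A **sweep** applies each of $K_1,\dots,K_{n-1}$ once, in a prescribed order that may change from one sweep to the next. Logarithms are natural.

**Theorem 1.** *For every weakly monotone $p$, every such order $\prec$, and $0<\varepsilon\le\frac14$,*
$$t_{\rm mix}(\varepsilon)\le\big\lceil 10\,n^3\log(n/\varepsilon)\big\rceil .$$
*For fixed $\varepsilon$, we have $t_{\rm mix}(\varepsilon)\le(16/\pi^2+o(1))\,n^3\log n$, uniformly in $p$ and $\prec$. Moreover, any $\lceil10\,n^2\log(n/\varepsilon)\rceil$ sweeps bring every starting state within distance $\varepsilon$ of $\mu$.*

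Thus no monotone bias slows the shuffle by more than an absolute constant factor, and the worst mixing time in Fill's class is $\Theta(n^3\log n)$.

Theorem 1 follows from an entropy estimate. Write $D(\nu\|\mu)=\sum_\sigma\nu(\sigma)\log\frac{\nu(\sigma)}{\mu(\sigma)}$.

**Theorem 2.** *Under the same hypotheses, for every $0<\beta<\pi/2$, every probability measure $\nu\ll\mu$, and every integer $t\ge0$,*
$$D(\nu P^t\|\mu)\le\frac{e^{-\beta^2t/(2n^3)}}{\cos\beta}\,D(\nu\|\mu).$$
*After $T$ sweeps, the same bound holds with $T/n^2$ in place of $t/n^3$.*

The order in Theorem 1 is attained well beyond the unbiased case. Call $C\subseteq[n]$ a **class** if $p_{ab}=\frac12$ and $p_{ac}=p_{bc}$ for all distinct $a,b\in C$ and all $c\notin C$.

**Proposition 3.** *Let $\prec$ be empty and let $p$ be weakly monotone with a class of size $m$. Then, as $m\to\infty$,*
$$t_{\rm mix}\ge(\pi^{-2}-o(1))\,(n-1)\,m^2\log m .$$
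*Consequently, for fixed $k$, every weakly monotone $k$-class chain has $t_{\rm mix}=\Theta(n^3\log n)$.*

The usual route to an optimal mixing bound is a log-Sobolev inequality. That route is unavailable here. Let $\rho$ be the modified log-Sobolev constant, the largest number such that $D(\nu e^{t(P-I)}\|\mu)\le e^{-\rho t}D(\nu\|\mu)$ for all $\nu$ and all $t\ge0$.

**Proposition 4.** *For $n$ divisible by 3, there is a monotone $p$, with $p_{ab}\in\{\frac12,\frac23\}$ for $a<b$, for which $\rho=O(n^{-4}\log^2n)$.*

So entropy decay at a rate of order $n^{-3}$ requires a prefactor larger than 1, as in Theorem 2.

### Method and credits

Let $H_k(\nu)$ be the relative entropy of the law of the first $k$ cards under $\nu$ with respect to their law under $\mu$. The main new inequality is
$$H_k(\nu K_k)\le\tfrac12\big(H_{k-1}(\nu)+H_{k+1}(\nu)\big).$$
We deduce it from a quadratic inequality for the first two cards in equilibrium.

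The induction proving that quadratic inequality follows the pattern of Oppenheim's trickle-down theorem [17], the Bochner method of Shenfeld and van Handel [20], and the combinatorial atlas of Chan and Pak [5], who study related matrices for linear extensions. Greaves and Zhu [9] also square an operator, a different one, and reduce to three cards. The passage from a quadratic inequality to entropy is modelled on [1, 6]. Morris [16] used the position-by-position chain rule for entropy to study shuffles. The trigonometric weights come from Wilson [21].

## 2. Preliminaries

Reversing the positions and replacing each label $a$ by $n+1-a$ exchanges (R) and (L). It also sends $\prec$ to another order of the allowed kind. We therefore assume (R).

For $a<b$ we have $0\le q_{ab}\le1$. Moreover,
$$q_{ab}\,(q_{ab}-q_{ac})\ge0\qquad(a<b<c). \tag{2}$$
Indeed, if $q_{ab}>0$, then $q_{ab}=p_{ba}/p_{ab}\ge p_{ca}/p_{ac}\ge q_{ac}$. We extend the notation by setting $q_{uv}=1$ for $u>v$.

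For nonempty $S\subseteq[n]$, let $\mu_S$ be the measure on orderings of $S$ defined as in (1), using only pairs in $S$. It is well defined because the increasing ordering has weight 1. We write $\mu_S(u)$, $\mu_S(uv)$ and $\mu_S(uvw)$ for the probabilities that the ordering begins with the indicated word. Two facts follow directly from (1).

- **(F1)** Conditionally on a prefix of positive probability, the set $S'$ of remaining cards is ordered according to $\mu_{S'}$.
- **(F2)** If $a<b$, replacing adjacent letters $ab$ in a prefix by $ba$ multiplies its probability by $q_{ab}$.

On the support of $\mu_S$, an update of two cards $a<b$ puts $a$ first with probability $1/(1+q_{ab})$.

We use the standard properties of relative entropy: convexity, the chain rule, data processing, Pinsker's inequality $\|\nu-\mu\|_{\rm TV}^2\le\frac12D(\nu\|\mu)$, and
$$D(\nu\|\mu)\ge\mathbb E_\nu\log F-\log\mathbb E_\mu F\qquad(F>0). \tag{3}$$
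See [19] for these, and [13] for background on mixing times.

## 3. A quadratic inequality for the first two cards

**Lemma 5.** *For every $S\subseteq[n]$ with $|S|\ge2$ and every $x\in\mathbb R^S$,*
$$Q_S(x):=\sum_{\substack{a,b\in S\\a<b}}\mu_S(ab)\Big[(1-q_{ab})x_a^2+2q_{ab}x_ax_b\Big]\le\Big(\sum_{u\in S}\mu_S(u)x_u\Big)^2 .$$

**Proof.** Put
$$\mathcal E(x)=\sum_{a<b}\mu_S(ba)(x_a-x_b)^2 .$$
By (F2), $\sum_u\mu_S(u)x_u^2=\sum_{a<b}\mu_S(ab)(x_a^2+q_{ab}x_b^2)$. Hence $Q_S(x)=\sum_u\mu_S(u)x_u^2-\mathcal E(x)$, and the lemma is equivalent to
$$\operatorname{Var}_{\mu_S}(x_{\sigma_1})\le\mathcal E(x). \tag{4}$$

We use induction on $|S|$. If $S=\{a<b\}$ and $q=q_{ab}$, then (4) reads
$$\frac q{(1+q)^2}(x_a-x_b)^2\le\frac q{1+q}(x_a-x_b)^2,$$
which is true. Now let $|S|\ge3$.

*Step 1: an operator on the possible first cards.* Let $V=\{u:\mu_S(u)>0\}$, and give $\mathbb R^V$ the inner product with weights $\mu_S(u)$. For $u\ne v$ set $\kappa(u,v)=\mu_S(uv)\,q_{uv}$. By (F2),
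$$\kappa(a,b)=\kappa(b,a)=\mu_S(ba)\qquad(a<b).$$
So $\kappa$ is symmetric, and it vanishes unless both arguments lie in $V$. In particular, both sides of (4) depend only on the restriction of $x$ to $V$. The operator
$$(Lx)_u=\frac1{\mu_S(u)}\sum_{v\ne u}\kappa(u,v)(x_u-x_v),\qquad u\in V,$$
is self-adjoint and satisfies $\langle x,Lx\rangle=\mathcal E(x)\ge0$.

Its kernel consists of the constants. To see this, let $a_0=\min S$ and $u\in V\setminus\{a_0\}$. By (F1), $\kappa(u,a_0)=\mu_S(u)\,\mu_{S\setminus u}(a_0)>0$. Thus $\kappa$ connects every other element of $V$ to $a_0$.

It now suffices to prove
$$\|Lx\|^2\ge\mathcal E(x)\quad\text{for all }x. \tag{5}$$
Indeed, (5) gives $\lambda^2\ge\lambda$ for every eigenvalue $\lambda$ of $L$. Every nonzero eigenvalue is then at least 1, and (4) follows.

*Step 2: the induction hypothesis.* For $u\in S$ and $v\in S\setminus u$, put $y^u_v=q_{uv}(x_u-x_v)$. By (F1),
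$$(Lx)_u=\sum_{v\ne u}\mu_{S\setminus u}(v)\,y^u_v\qquad(u\in V).$$
The induction hypothesis gives $(Lx)_u^2\ge Q_{S\setminus u}(y^u)$. Multiplying by $\mu_S(u)$ and summing, we get
$$\|Lx\|^2\ge\sum_{u\in S}\ \sum_{\substack{v<w\\ v,w\ne u}}\mu_S(uvw)\Big[(1-q_{vw})(y^u_v)^2+2q_{vw}\,y^u_vy^u_w\Big]. \tag{6}$$
The terms with $u\notin V$ are zero.

*Step 3: comparison on each triple.* Fix $a<b<c$ in $S$, and write
$$r=q_{ab},\qquad s=q_{ac},\qquad z=q_{bc},\qquad W=\mu_S(abc),\qquad \Delta_{uv}=(x_u-x_v)^2 .$$
By (F2),
$$\mu_S(bac)=Wr,\qquad\mu_S(cab)=Wsz,\qquad\mu_S(cba)=Wrsz .$$
The triple contributes three terms to (6), from $uvw=abc$, $bac$ and $cab$. They are $W$ times, respectively,
$$\begin{aligned}
&(1-z)r^2\,\Delta_{ab}+2rsz\,(x_a-x_b)(x_a-x_c),\\
&r(1-s)\,\Delta_{ab}+2rsz\,(x_b-x_a)(x_b-x_c),\\
&sz(1-r)\,\Delta_{ac}+2rsz\,(x_c-x_a)(x_c-x_b).
\end{aligned}$$
The three cross terms add up to $rsz(\Delta_{ab}+\Delta_{ac}+\Delta_{bc})$. The total contribution is therefore
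$$W\Big[\big(r+r(1-z)(r-s)\big)\Delta_{ab}+sz\,\Delta_{ac}+rsz\,\Delta_{bc}\Big]. \tag{7}$$

On the other hand, $\mathcal E(x)$ is the sum of $\mu_S(uvw)\Delta_{uv}$ over all three-letter prefixes with $u>v$. Our triple contributes through $bac$, $cab$ and $cba$, giving
$$W\big[r\,\Delta_{ab}+sz\,\Delta_{ac}+rsz\,\Delta_{bc}\big]. \tag{8}$$
Subtracting (8) from (7) leaves
$$W\,(1-z)\,r\,(r-s)\,\Delta_{ab},$$
which is nonnegative by (2). Summing over all triples proves (5). ∎

## 4. The heat inequality for prefix entropies

For a law $\nu\ll\mu_S$ on orderings of $S$, let $H^S_k(\nu)$ be the relative entropy of the law of its first $k$ cards with respect to their law under $\mu_S$.

**Lemma 6.** *If $|S|\ge2$ and $\nu\ll\mu_S$, then $H_1^S(\nu K_1)\le\frac12H_2^S(\nu)$.*

**Proof.** By continuity we may assume that $\nu$ and $\mu_S$ have the same support. Let $\xi$ be the law of the first card under $\nu K_1$. Put $g_u=\xi(u)/\mu_S(u)$ when $\mu_S(u)>0$, and $g_u=1$ otherwise. Since $K_1$ preserves $\mu_S$, we have $g>0$ and $\sum_u\mu_S(u)g_u=1$.

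Define a function $F$ of the first two cards as follows. If they are $a<b$, in either order, and $q=q_{ab}$, set
$$F=g_a^{2/(1+q)}\,g_b^{2q/(1+q)} .$$
The update puts $a$ first with probability $1/(1+q)$ and $b$ first with probability $q/(1+q)$. Hence
$$\mathbb E_\nu\log F=2\sum_u\xi(u)\log g_u=2H_1^S(\nu K_1).$$

Since $0\le q\le1$, the weighted arithmetic–geometric mean inequality gives
$$F=(g_a^2)^{\frac{1-q}{1+q}}(g_ag_b)^{\frac{2q}{1+q}}\le\frac{(1-q)g_a^2+2q\,g_ag_b}{1+q}.$$
Under $\mu_S$, the first two cards form the set $\{a,b\}$ with probability $(1+q)\mu_S(ab)$. Therefore $\mathbb E_{\mu_S}F\le Q_S(g)\le1$, by Lemma 5.

Applying (3) to the laws of the first two cards gives $H_2^S(\nu)\ge2H_1^S(\nu K_1)$. ∎

Write $H_k=H_k^{[n]}$. The first $n-1$ cards determine the last one, so
$$0=H_0(\nu)\le H_1(\nu)\le\dots\le H_{n-1}(\nu)=H_n(\nu)=D(\nu\|\mu). \tag{9}$$

**Proposition 7.** *For $\nu\ll\mu$ and $1\le j,k\le n-1$,*
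$$H_k(\nu K_j)\le\begin{cases}H_k(\nu),&j\ne k,\\[2pt] \frac12\big(H_{k-1}(\nu)+H_{k+1}(\nu)\big),&j=k.\end{cases}$$

**Proof.** If $j>k$, the update does not touch the first $k$ cards. If $j<k$, it acts on them as a Markov kernel that preserves their law under $\mu$, and data processing applies.

Let $j=k$. The update does not change the prefix $\omega$ of length $k-1$. Let $S(\omega)$ be the set of remaining cards, and let $\nu^\omega$ be the conditional law of their order under $\nu$. By the chain rule, (F1) and Lemma 6,
$$\begin{aligned}
H_k(\nu K_k)-H_{k-1}(\nu)&=\sum_\omega\nu(\omega)\,H_1^{S(\omega)}(\nu^\omega K_1)\\
&\le\frac12\sum_\omega\nu(\omega)\,H_2^{S(\omega)}(\nu^\omega)
=\frac12\big(H_{k+1}(\nu)-H_{k-1}(\nu)\big).
\end{aligned}$$
Rearranging gives the claim. ∎

## 5. Proofs of the main theorems

**Proof of Theorem 2.** Put $\alpha=\beta/n$ and
$$\phi_k=\cos\big(\alpha(n-\tfrac12-k)\big),\qquad0\le k\le n .$$
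Then
$$\cos\beta\le\phi_k\le1,\qquad\phi_n=\phi_{n-1},\qquad\tfrac12(\phi_{k-1}+\phi_{k+1})=\phi_k\cos\alpha .$$
Define
$$M(\nu)=\max_{1\le k\le n-1}\frac{H_k(\nu)}{\phi_k}.$$
By (9), the bound $H_k(\nu)\le M(\nu)\phi_k$ also holds for $k=0$ and $k=n$, and
$$D(\nu\|\mu)\le M(\nu)\le\frac{D(\nu\|\mu)}{\cos\beta}. \tag{10}$$
Proposition 7 now gives, for $1\le k\le n-1$,
$$H_k(\nu K_k)\le M(\nu)\phi_k\cos\alpha,\qquad H_k(\nu K_j)\le H_k(\nu)\le M(\nu)\phi_k\quad(j\ne k). \tag{11}$$

Each $H_k$ is convex in $\nu$. Averaging (11) over $j$ therefore yields
$$M(\nu P)\le\Big(1-\frac{1-\cos\alpha}{n-1}\Big)M(\nu).$$
Since $1-\cos\alpha\ge\frac{\alpha^2}2\big(1-\frac{\alpha^2}{12}\big)\ge\frac{\alpha^2}2\cdot\frac{n-1}n$, the factor is at most $e^{-\beta^2/(2n^3)}$. Iterating and using (10) proves the first claim.

Now consider a sweep started from $\nu$. By (11), no update increases $M$. Just after $K_k$ is applied, $H_k$ is at most $M(\nu)\phi_k\cos\alpha$, and the remaining updates of the sweep do not increase it. So the sweep multiplies $M$ by at most $\cos\alpha\le e^{-\beta^2/(2n^2)}$. Again (10) finishes the proof. ∎

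The initial entropy can be arbitrarily large when some $p_{ab}$ is close to 1, and it can be infinite when $p_{ab}=1$. A truncation removes this dependence.

**Proof of Theorem 1.** Consider a run of $t\ge1$ updates, either $t$ steps of $P$ or $T$ sweeps with $t=(n-1)T$. Put $\theta=t/n^3$ in the first case and $\theta=T/n^2$ in the second.

Let $\delta=\varepsilon/(4t)$, and set $\tilde p_{ab}=\min(p_{ab},1-\delta)$ for $a<b$. The array $\tilde p$ is weakly monotone. From the same starting state, the runs with $p$ and $\tilde p$ can be coupled to agree with probability at least $1-t\delta=1-\varepsilon/4$.

Let $\tilde\mu$ be the measure (1) for $\tilde p$. Every $\sigma\in\mathcal L$ has weight between $\delta^{\binom n2}$ and 1, and $|\mathcal L|\le n!\le2^{\binom n2}$. Thus the relative entropy of any starting state is
$$\log\frac1{\tilde\mu(\sigma)}\le\binom n2\log\frac2\delta\le\frac{n^2}2\log\frac{8t}\varepsilon .$$

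Apply Theorem 2 and Pinsker's inequality to $\tilde p$, and use the triangle inequality through $\tilde\mu$. The laws of the original run from any two starting states are then at total variation distance at most
$$\frac\varepsilon2+n\left(\frac{e^{-\beta^2\theta/2}}{\cos\beta}\,\log\frac{8t}\varepsilon\right)^{1/2}. \tag{12}$$
Averaging one of the starting states over $\mu$ shows that (12) also bounds the distance to $\mu$.

For the explicit bounds take $\beta=1$, so that $\cos\beta>\frac12$, and put $N=n/\varepsilon\ge8$. For the stated numbers of steps or sweeps, $\theta\ge10\log N$ and $t\le11n^3\log N$. Hence $8t/\varepsilon\le88\varepsilon^2N^3\log N\le N^5$. The second term in (12) is at most
$$n\,(10N^{-5}\log N)^{1/2}=\varepsilon\,(10N^{-3}\log N)^{1/2}\le\varepsilon/2 .$$

For the asymptotic bound, fix $c>16/\pi^2$ and choose $\beta<\pi/2$ with $c\beta^2>4$. At $t=\lceil cn^3\log n\rceil$, the second term in (12) tends to zero. ∎

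## 6. Sharpness

We use the censoring inequality of Peres and Winkler [18, Theorem 1.1]. It says that if a monotone spin system starts from its top configuration, then omitting some updates from a fixed sequence of single-site heat-bath updates makes the final configuration stochastically larger. The rest of the next proof is Wilson's method [21].

**Proof of Proposition 3.** Start from the identity, and call the cards of the class *stars*. Generate the chain from three independent sources: the chosen positions, the randomness for updates not involving two stars, and fair coins for updates of two stars. The first two sources determine the set of positions occupied by stars at all times.

Set $J_t=i$ if the left position chosen at step $t$ holds the $i$th star from the left, where $1\le i<m$. Set $J_t=0$ otherwise. Given the past, each such $i$ has probability $1/(n-1)$, so the $J_t$ are independent and identically distributed.

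The relative order of the stars undergoes a fair swap at $(i,i+1)$ when $J_t=i$ and those two stars are adjacent. Conditionally on the first two sources, it is therefore a censored version of the *free* process, which makes the fair swap whenever $J_t=i$.

Mark the $\ell=\lfloor m/2\rfloor$ smallest stars, and let $h_i$ count the marked stars among the first $i$ stars. A fair swap at $(i,i+1)$ is a heat-bath update of $h_i$ for the uniform measure on such paths. This system is monotone, and we start at its top. By censoring, the increasing statistic
$$\Phi=\sum_{i=1}^{m-1}\Big(h_i-\frac{i\ell}m\Big)\sin\frac{\pi i}m$$
is stochastically at least as large in the true process as in the free process.

An update replaces $h_i$, in expectation, by $\frac12(h_{i-1}+h_{i+1})$. In the free process, therefore,
$$\mathbb E[\Phi_{t+1}\mid\text{past}]=(1-\gamma)\Phi_t,\qquad\gamma=\frac{1-\cos(\pi/m)}{n-1}.$$
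A step changes $\Phi$ by at most 1, and does so with probability at most $m/(n-1)$. Hence
$$\operatorname{Var}\Phi_{t+1}\le(1-\gamma)^2\operatorname{Var}\Phi_t+\frac m{n-1},$$
which gives $\operatorname{Var}\Phi_t=O(m^3)$ uniformly in $t$.

Under $\mu$ the relative order of the stars is uniform, and this is also the limit law of the free process. So under $\mu$ the statistic $\Phi$ has mean 0 and variance $O(m^3)$.

Finally, $\Phi_0=\Theta(m^2)$. For fixed $\eta\in(0,1)$ and $t\le(1-\eta)\frac{\log m}{2\gamma}$, the free process has $\mathbb E\Phi_t/m^{3/2}\to\infty$. By Chebyshev's inequality and the stochastic domination, the true chain at time $t$ is at distance $1-o(1)$ from $\mu$. Since $1/(2\gamma)\sim(n-1)m^2/\pi^2$, the lower bound follows.

With $k$ classes, one class has $m\ge n/k$, and Theorem 1 gives the matching upper bound. ∎

**Proof of Proposition 4.** Let $n=3m$, and split $[n]$ into consecutive intervals $A<B<C$ of size $m$. Put $p_{ac}=\frac23$ for $a\in A$ and $c\in C$, and leave all other pairs unbiased. This array satisfies both (R) and (L).

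Let $Y(\sigma)$ count the inverted pairs in $A\times C$. Then $\mu(\sigma)=2^{-Y(\sigma)}/Z$ with $1\le Z\le n!$. The Shannon entropy of any $\nu$ lies in $[0,\log n!]$, so
$$\big|D(\nu\|\mu)-(\log2)\,\mathbb E_\nu Y\big|\le n\log n. \tag{13}$$

Start the continuous-time chain from the decreasing ordering, where $Y=m^2$. Until a card of $A$ is adjacent to a card of $C$, it can be coupled to agree with the unbiased chain. In that chain, each card performs a reflected simple random walk with jump rate at most $1/(n-1)$.

Take $t=c_0n^3/\log n$ for a small constant $c_0>0$. By the maximal Chernoff bound for random walk and a union bound, with probability $1-O(n^{-2})$ no card moves a distance $m/3$ by time $t$. On that event $Y$ still equals $m^2$.

By (13), the relative entropies at times 0 and $t$ are both $m^2\log2+O(n\log n)$. Hence $e^{-\rho t}\ge1-O(n^{-1}\log n)$, which gives $\rho=O(n^{-4}\log^2n)$. ∎

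## 7. The remaining constant

Asymptotically, the worst mixing time over monotone biases lies between $\pi^{-2}n^3\log n$ and $16\pi^{-2}n^3\log n$. We have not determined the leading constant. We conjecture that it is $\pi^{-2}$, so that the unbiased shuffle is asymptotically the slowest.
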